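\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{remark}
\newtheorem{remar}[prop]{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\gr}{gr}

\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathcal F}
\newcommand{\EE}{\mathcal E}
\newcommand{\MM}{\mathcal M}
\newcommand{\XX}{\mathcal X}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Shat}{\check{\mathcal S}}
\newcommand{\Et}{\widetilde E}
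\newcommand{\mm}{\mathfrak m}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\et}{\mathrm{\acute{e}t}}

\title{On a local proof of a theorem of V. Pa\v{s}k\={u}nas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short local proof of Pa\v{s}k\={u}nas's theorem that Scholze's $p$-adic Jacquet--Langlands functor takes non-zero values of dimension one in the residually reducible, generic case for $\GL_2(\Qp)$. We do this by identifying the value of the functor on an irreducible mod $p$ principal series with a local Galois cohomology group. The theorem, and the vanishing result of Ludwig that was used to prove it, then follow from classical facts about the cohomology of local fields.
\end{abstract}

\maketitle

\section{Introduction}

Fix finite extensions $F$ and $L$ of $\Qp$. The second is our coefficient field, and $\OO$, $\varpi$, $k$ denote its valuation ring, a uniformizer and the residue field. Put $G=\GL_2(F)$, let $B\subset G$ be the upper triangular subgroup and let $D$ be the quaternion division algebra over $F$.

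By descent along the Lubin--Tate tower, Scholze \cite{scholze} turns a smooth $\OO$-torsion representation $\pi$ of $G$ into an \'etale sheaf $\FF_\pi$ on $\PP^1_{\Cp}$, and hence into smooth representations
$$\Sc^i(\pi):=H^i_{\et}(\PP^1_{\Cp},\FF_\pi)$$
of $D^\times$. Let $\Pi$ be an admissible unitary $L$-Banach space representation of $G$ and let $\Theta\subset\Pi$ be an open bounded $G$-stable lattice. Following \cite{pas}, one gives $\varprojlim_m\Sc^1(\Theta/\varpi^m)$ the $p$-adic topology, passes to the largest Hausdorff torsion-free quotient and inverts $p$. The result is a Banach space representation $\Shat^1(\Pi)$ of $D^\times$. We reprove the main theorem of \cite{pas} together with its quantitative refinement. As there, $p>2$ in these two statements.

\begin{thm}[{\cite[Thm.\,1.1]{pas}}]\label{thm_A}
Let $F=\Qp$, and let $\Pi$ be attached by the $p$-adic local Langlands correspondence to a continuous representation $r:G_{\Qp}\to\GL_2(L)$. Suppose that $\bar r^{\mathrm{ss}}$ is the sum of two characters $\chi_1,\chi_2:G_{\Qp}\to k^\times$, whose ratio is neither the mod $p$ cyclotomic character $\omega$ nor its inverse. Then $\Shat^1(\Pi)$ is non-zero.
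\end{thm}

\begin{thm}[{\cite[Thm.\,1.2]{pas}}]\label{thm_B}
Under the same hypotheses $\Shat^1(\Pi)$ is admissible of $\delta$-dimension one.
\end{thm}

The definition of the $\delta$-dimension is recalled in section \ref{section_main}.

The proof in \cite{pas} is global. Ludwig's theorem \cite{ludwig} makes $\Sc^1$ exact on the relevant block of representations. A representation in the block on which $\Sc^1$ does not vanish is then found in a space of automorphic forms. This takes the weight part of Serre's conjecture, Scholze's comparison of $\Sc^1$ with the completed cohomology of Shimura curves, and the classical Jacquet--Langlands correspondence. The dimension is obtained from local--global compatibility, the description of the centre of the block and non-commutative miracle flatness.

We compute the functor instead. Let $E$ be the unramified quadratic extension of $F$, embedded in $D$, and let $E^1\subset E^\times$ be the group of elements of norm one. Let $E_\infty\subset E^{\mathrm{ab}}$ be the anticyclotomic extension, that is, the field fixed by the image of $F^\times$ under the Artin map of $E$. Since $\Gal(E^{\mathrm{ab}}/E_\infty)$ is the profinite completion of $F^\times$, a smooth character $F^\times\to k^\times$ defines a character of $G_{E_\infty}$.

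\begin{thm}\label{thm_C}
Let $p$ and $F$ be arbitrary. Let $\pi=\Ind_B^G\eta_1\otimes\eta_2$, where $\eta_1,\eta_2:F^\times\to k^\times$ are smooth characters such that $\chi:=\eta_1\eta_2^{-1}$ is non-trivial. Then
$$\Sc^i(\pi)\cong H^i(E_\infty,\chi),\quad\forall i\ge 0,$$
and these groups vanish for $i\neq1$. If $\Gamma$ is an open torsion-free subgroup of $E^1$ then
\begin{equation}\label{count}
\dim_k\Sc^1(\pi)^\Gamma=[E:\Qp]\,[E^\times:F^\times\Gamma]+\epsilon,\quad\text{with }\epsilon\in\{0,1\}.
\end{equation}
In particular, $\Sc^1(\pi)$ is infinite dimensional.
\end{thm}

The idea is the following. The quotient of the infinite level Lubin--Tate space by the mirabolic subgroup is a punctured perfectoid disc, on which a uniformizer of $F$ acts by raising the coordinate $t$ to a power of $p$. By Artin--Schreier theory, the mod $p$ cohomology of the disc modulo a power of this automorphism is the cohomology of two commuting operators on a ring of power series in $t$. A suitable product of the two operators acts on the coefficients alone, and taking its cohomology first replaces $\Cp^\flat$ by a finite field. What remains is the tilt of a Lubin--Tate extension of $E$. Formula \eqref{count} is then Tate's Euler characteristic formula, and Theorems \ref{thm_A} and \ref{thm_B} follow by d\'evissage.

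No automorphic forms or Shimura curves appear, and we assume neither Ludwig's theorem nor Scholze's finiteness theorem. The one substantial geometric input is the Scholze--Weinstein description of the Lubin--Tate space. It is already present in the original proof, since it underlies the duality of towers used in Scholze's comparison. About the $p$-adic local Langlands correspondence we use only its compatibility with reduction modulo $\varpi$.

\subsection{Earlier work}
The geometry that we use is known. Realizing parabolic induction as a direct image from a quotient of the tower is Ludwig's idea \cite{ludwig}, see also \cite{JLH}. Hansen \cite[Thm.\,A.1.3, Cor.\,A.1.4]{JLH}, building on Weinstein \cite{weinstein}, described the quotient by $B$ in terms of the Lubin--Tate extension of $E$, in order to prove locally that it is perfectoid. This is the work closest to ours, and Lemma \ref{torsor} is a variant of his description. Yi \cite{yi} has extended that geometry to higher rank and deduced further vanishing bounds. Exchanging one partial Frobenius for the other is the mechanism of Drinfeld's lemma, and Proposition \ref{disc} is an elementary cohomological instance of it, compare \cite{weinstein}, \cite[Lecture 16]{berkeley}. The passage from Artin--Schreier theory to Galois cohomology in characteristic zero is familiar from \cite{herr}. Our contribution is to combine these ideas so as to compute $\Sc^1(\pi)$.

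Later results on the size of $\Sc^1$ include those of Hu--Wang \cite{HW} and Dospinescu--Pa\v{s}k\={u}nas--Schraen \cite{DPS}, which use patching. Hansen--Mann \cite[Thm.\,1.7]{HM} show by a local duality theorem that, for any $F$, the values of $\Sc^1$ on the two principal series in a generic pair are either both zero or both of dimension $[F:\Qp]$. For $F=\Qp$ they exclude the first alternative by quoting \cite{pas}, and they conjecture that it never occurs. Theorem \ref{thm_C} confirms this.

The global applications \cite[Thms.\,1.3, 1.4]{pas} combine Theorems \ref{thm_A} and \ref{thm_B} with local--global compatibility. We do not revisit that step.

\subsection{Outline}
Section \ref{notation} fixes conventions and states the geometric results that we quote. Section \ref{local} proves Theorem \ref{thm_C}, and section \ref{section_main} deduces Theorems \ref{thm_A} and \ref{thm_B}.

\section{Notation}\label{notation}

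We write $C^\infty(T,k)$ for the locally constant functions $T\to k$. The representation $\Ind_B^G\eta_1\otimes\eta_2$ consists of the $h\in C^\infty(G,k)$ with $h(bg)=\eta_1(b_{11})\eta_2(b_{22})h(g)$ for $b\in B$, and $G$ acts by right translation. It is irreducible if $\eta_1\ne\eta_2$, see \cite{bl}. Cohomology of a field means Galois cohomology, and cohomology of a space means \'etale cohomology.

We view $E$ inside $\Cp$ and denote its residue field by $\mathbb F_q$. The map $\Art:E^\times\to\Gal(E^{\mathrm{ab}}/E)$ sends uniformizers to geometric Frobenius elements. Fix a uniformizer $\varpi_F$ of $F$ and a Lubin--Tate formal $\OO_E$-module for $\varpi_F$. For $a\in\OO_E$ let $[a](t)\in\mathbb F_q[[t]]$ be the reduction of the series giving multiplication by $a$. Thus $[\varpi_F](t)=t^q$. We put
$$N:=|k^\times|,\qquad Q:=q^N,\qquad Z:=F^\times/\varpi_F^{N\ZZ}.$$
The group $Z$ is profinite, and every smooth character $F^\times\to k^\times$ factors through it.

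Let $\Et$ be the compositum of the Lubin--Tate extension of $E$ attached to $\varpi_F$ with the unramified extension of $E$ of degree $N$. The Artin map identifies $\Gal(\Et/E)$ with $E^\times/\varpi_F^{N\ZZ}$ and $\Gal(\Et/E_\infty)$ with $Z$. The completion of $\Et$ is a perfectoid field with tilt
$$\mathbf E:=\mathbb F_Q(\!(t^{1/p^\infty})\!),$$
the completed perfection of $\mathbb F_Q(\!(t)\!)$. For $u\in\OO_E^\times$, the automorphism $\Art(u)$ of $\mathbf E$ fixes $\mathbb F_Q$ and sends $t$ to $[u](t)$, while $\Art(\varpi_F)$ fixes $t$ and acts on $\mathbb F_Q$ by $c\mapsto c^{1/q}$. Tilting gives $\Gal(\Et/E)$-equivariant isomorphisms
\begin{equation}\label{tilt}
H^i(\Et,\Fp)\cong H^i(\mathbf E,\Fp).
\end{equation}
For these facts see \cite[\S1.4]{schneider} and \cite[Thm.\,3.7]{perfectoid}.

For a perfectoid space $S$ over $\Cp$ let $\XX_S$ be the Fargues--Fontaine curve attached to $S^\flat$ and $F$. It contains $S$ as a Cartier divisor. Let $\EE$ be the bundle $\OO_{\XX_S}(1/2)$, which is the direct image of the standard line bundle of degree one on the curve $\XX_S\otimes_FE$ attached to $E$. It carries an action of $D\supset E$, and if $S$ is a geometric point then it is stable of rank $2$ and degree $1$, see \cite{FF}. Since line bundles on $\XX_{\Cp}$ are classified by their degree, we may fix a section $s$ of $\det\EE$ over $\XX_{\Cp}$ whose pullback to each $\XX_S$ cuts out the divisor $S$. We write $\underline F(S)$ for the continuous functions $|S|\to F$. We use three standard results.

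\begin{itemize}
\item[(a)] One has $H^0(\XX_S,\OO_{\XX_S})=\underline F(S)$, and every class in $H^1(\XX_S,\OO_{\XX_S})$ vanishes pro-\'etale locally on $S$, \cite[Prop.\,II.2.5(ii)]{FS}.

\item[(b)] For $S=\Spa(R,R^+)$ there is a natural bijection between $H^0(\XX_S,\EE)$ and the set of topologically nilpotent elements of $R^\flat$, under which $a\in\OO_E$ acts by $t\mapsto[a](t)$. This is \cite[Prop.\,II.2.2]{FS} for the field $E$.

\item[(c)] The $S$-points of the infinite level Lubin--Tate space $\MM$ over $\Cp$ are the injections $u:\OO_{\XX_S}^2\to\EE$ whose cokernel is a line bundle on the divisor $S$. The groups $G$ and $D^\times$ act by composition, on the right and on the left respectively. The Gross--Hopkins period map $\MM\to\PP^1_{\Cp}$ is a $D^\times$-equivariant pro-\'etale $G$-torsor, and $\MM_0:=\MM/\GL_2(\OO_F)\to\PP^1_{\Cp}$ is an \'etale surjection of rigid spaces. See \cite[\S6]{SW}, and \cite[Appendix A]{JLH} for this formulation.
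\end{itemize}

Quotients are formed in pro-\'etale sheaves. We write a point $u$ of $\MM$ as the pair of sections $(x,y)=(u(e_1),u(e_2))$, where $e_1,e_2$ is the standard basis of $F^2$.

For $U$ \'etale over $\PP^1_{\Cp}$, the group $\FF_\pi(U)$ consists of the locally constant maps $h:|U\times_{\PP^1}\MM|\to\pi$ with $h(ug)=g^{-1}h(u)$, see \cite[Prop.\,3.1]{scholze}. Over $\MM_0$ this sheaf is the direct limit of the local systems attached to the finite $\GL_2(\OO_F)$-stable submodules of $\pi$. Hence $\pi\mapsto\FF_\pi$ is exact and commutes with direct sums. The $\Sc^i$ therefore form a cohomological functor, and they commute with direct sums since $\PP^1_{\Cp}$ is quasi-compact and quasi-separated. The action of $D^\times$ on them is smooth by \cite[Prop.\,2.8]{scholze}.

In section \ref{local} the abelian group $E^\times$ acts on cohomology by pullback. This is inverse to the usual left action, which makes no difference to invariants. Some authors compose the action of $G$ on $\MM$ with $g\mapsto{}^tg^{-1}$. This replaces a principal series by a twist, so Theorem \ref{thm_C} does not depend on that choice.

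\section{Principal series}\label{local}

\subsection{The quotient by the mirabolic subgroup}

Let $Y(S)$ be the set of sections of $\EE$ over $\XX_S$ which are non-zero over every geometric point of $S$. By (b), $Y$ is the perfectoid space over $\Cp$ whose tilt $Y^\flat$ is the perfectoid punctured disc $0<|t|<1$ over $\Cp^\flat$. The element $\varpi_F^N$ acts on $Y^\flat$ by $t\mapsto t^Q$, hence freely and properly discontinuously. So
$$X:=Y/\varpi_F^{N\ZZ}$$
is a perfectoid space, and $Y\to X$ is a Galois covering with group $\ZZ$. Let $P=\bigl(\begin{smallmatrix}1&*\\0&*\end{smallmatrix}\bigr)$ be the stabilizer of $e_1$ in $G$.

\begin{lem}\label{torsor}
A pair $(x,y)$ of sections of $\EE$ lies in $\MM(S)$ if and only if $x\wedge y\in\underline F(S)^\times s$. The map $(x,y)\mapsto x$ is a $D^\times$-equivariant pro-\'etale $P$-torsor $\MM\to Y$.
\end{lem}

\begin{proof}
A section $x\in Y(S)$ vanishes nowhere on $\XX_S$. Indeed, this can be checked when $S$ is a geometric point, and then a non-zero section with a zero would lie in a line subbundle of degree at least $1$, contradicting the stability of $\EE$. We thus have an exact sequence
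\begin{equation}\label{koszul}
0\to\OO_{\XX_S}\xrightarrow{\ x\ }\EE\xrightarrow{\ x\wedge\ }\det\EE\to0.
\end{equation}

If $(x,y)\in\MM(S)$ then $x\wedge y$ generates the Fitting ideal of the cokernel, so it cuts out the divisor $S$. By (a) it lies in $\underline F(S)^\times s$. Conversely, if $x\wedge y\in\underline F(S)^\times s$ then $x\in Y(S)$, and \eqref{koszul} shows that $(x,y)$ is injective with cokernel $\det\EE/s\OO_{\XX_S}$, a line bundle on $S$.

Now fix $x\in Y(S)$. By \eqref{koszul} and (a), the equation $x\wedge y=s$ has a solution $y$ pro-\'etale locally on $S$. For the same reason, the $y'$ with $x\wedge y'\in\underline F(S)^\times s$ are exactly the sections $bx+cy$ with $b\in\underline F(S)$, $c\in\underline F(S)^\times$, and $b$, $c$ are unique. So $P$ acts simply transitively on the fibre above $x$.
\end{proof}

Consider the profinite $G$-set $\Sigma$ and the smooth $G$-representation $I$ given by
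$$\Sigma:=(F^2\setminus\{0\})/\varpi_F^{N\ZZ},\qquad I:=C^\infty(\Sigma,k),\qquad (gh)(v):=h(g^{-1}v).$$
The group $Z$ acts on $I$ by $(z^*h)(v)=h(zv)$, commuting with $G$.

\begin{lem}\label{shapiro}
There are $D^\times$-equivariant isomorphisms $\Sc^i(I)\cong H^i(X,k)$ for all $i\ge0$. For $z\in Z$ they identify $\Sc^i(z^*)$ with the pullback along $z:X\to X$.
\end{lem}

\begin{proof}
Since $G/P=F^2\setminus\{0\}$, Lemma \ref{torsor} says that $(u,v)\mapsto u(v)$ induces an isomorphism $(\MM\times\Sigma)/G\cong X$, where $(u,v)g=(ug,g^{-1}v)$. It matches the scalar actions of $Z$ on $\Sigma$ and on $X$. Let $f:X\to\MM/G=\PP^1_{\Cp}$ be the projection, which is $D^\times$-equivariant.

A section of $f_*k$ over $U$ is a $G$-invariant locally constant function on $|U\times_{\PP^1}\MM|\times\Sigma$. As $\Sigma$ is compact, this is the same as an equivariant locally constant map $|U\times_{\PP^1}\MM|\to I$. Hence $f_*k=\FF_I$.

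It remains to show that $R^if_*k=0$ for $i>0$, which may be checked over $\MM_0$. Write $\Sigma=\varprojlim_n\Sigma_n$, where $\Sigma_n$ is the finite set of orbits of the $n$-th principal congruence subgroup of $\GL_2(\OO_F)$. The base change of $f$ to $\MM_0$ is the inverse limit of the finite \'etale maps
$$f_n:(\MM\times\Sigma_n)/\GL_2(\OO_F)\to\MM_0.$$
\'Etale cohomology takes cofiltered limits of spatial diamonds to direct limits, \cite[Prop.\,14.9, Lem.\,15.6]{diamonds}. Applying this over affinoids \'etale over $\MM_0$ gives $(R^if_*k)|_{\MM_0}=\varinjlim_nR^if_{n*}k$, which is zero for $i>0$.
\end{proof}

\subsection{Cohomology of the punctured disc}

\begin{prop}\label{disc}
For all $i\ge0$ there is an isomorphism $H^i(X,k)\cong H^i(\Et,k)$, under which the pullback along $a\in E^\times$ corresponds to $\Art(a)$. Both sides vanish for $i\ge2$.
\end{prop}

\begin{proof}
We may take $k=\Fp$ and replace $X$ and $Y$ by their tilts, \cite[Thm.\,7.12]{perfectoid}. The ring of functions on $Y^\flat$ is
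$$A=\Bigl\{\sum_{j\in\ZZ[1/p]}c_jt^j\ :\ c_j\in\Cp^\flat,\quad |c_j|\rho^j\to0\ \text{ for all }0<\rho<1\Bigr\},$$
where the limit is taken along the complements of finite subsets of $\ZZ[1/p]$. The space $Y^\flat$ is an increasing union of affinoid perfectoid annuli. The structure sheaf is acyclic on each of them, \cite[Prop.\,7.13]{perfectoid}, and the restriction maps have dense image. By the Mittag-Leffler theorem for Banach spaces, it is acyclic on $Y^\flat$.

Write $Q=p^e$. Let $\varphi$ be the $p$-th power map of $A$, let $\sigma$ be the pullback along $\varpi_F^N$, and put $\tau:=\varphi^e\sigma^{-1}$. These are the automorphisms
$$\varphi\Bigl(\sum c_jt^j\Bigr)=\sum c_j^pt^{pj},\quad
\sigma\Bigl(\sum c_jt^j\Bigr)=\sum c_jt^{Qj},\quad
\tau\Bigl(\sum c_jt^j\Bigr)=\sum c_j^Qt^{j}.$$
They commute with each other and with $E^\times$. By the Artin--Schreier sequence, $\RG(Y^\flat,\Fp)$ is $E^\times$-equivariantly represented by the complex $A\xrightarrow{\varphi-1}A$, that is, by $\RG(\varphi^\ZZ,A)$. Descent along $Y\to X$ gives
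\begin{equation}\label{two_operators}
H^i(X,\Fp)\cong H^i(\varphi^\ZZ\times\sigma^\ZZ,A)=H^i(\varphi^\ZZ\times\tau^\ZZ,A),
\end{equation}
since $(\varphi,\sigma)$ and $(\varphi,\tau)$ are two bases of the same free abelian group.

We claim that the sequence
\begin{equation}\label{key}
0\to\mathbf E\to A\xrightarrow{\tau-1}A\to0
\end{equation}
is exact. A series is fixed by $\tau$ if and only if all its coefficients lie in $\mathbb F_Q$. For such a series the convergence condition says that only finitely many exponents below any given bound occur, and these series form the field $\mathbf E$. For surjectivity it is enough to solve $b^Q-b=c$ in $\Cp^\flat$ with $|b|\le|c|$, because doing so for each coefficient preserves the convergence condition. If $|c|<1$ take $b=-\sum_{n\ge0}c^{Q^n}$. If $|c|\ge1$ then any root will do. This proves the claim.

From \eqref{two_operators}, \eqref{key}, Artin--Schreier theory for the field $\mathbf E$, and \eqref{tilt} we obtain
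$$H^i(X,\Fp)\cong H^i(\varphi^\ZZ,\mathbf E)\cong H^i(\mathbf E,\Fp)\cong H^i(\Et,\Fp).$$
The second group vanishes for $i\ge2$. The first isomorphism is equivariant for the action of $E^\times$ on $\mathbf E\subset A$ by pullback. A unit $u$ acts there by $t\mapsto[u](t)$, which is $\Art(u)$. The element $\varpi_F$ acts by $\sum c_jt^j\mapsto\sum c_jt^{qj}$, which is $\Art(\varpi_F)$ followed by the $q$-th power map. As $\varphi$ acts trivially on $H^i(\varphi^\ZZ,\mathbf E)$, the two actions of $E^\times$ agree on cohomology.
\end{proof}

\subsection{Galois cohomology}

\begin{proof}[Proof of Theorem \ref{thm_C}]
Fix $\Gamma$ as in the statement. Then $\Gamma\cong\Zp^{[F:\Qp]}$, the subgroup $F^\times\Gamma$ has finite index in $E^\times$, and $F^\times\cap\Gamma=1$ because $F^\times\cap E^1=\{\pm1\}$. Let $E_\Gamma\subset E_\infty$ be the field fixed by $\Art(F^\times\Gamma)$. We have
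$$[E_\Gamma:E]=[E^\times:F^\times\Gamma],\qquad\Gal(\Et/E_\Gamma)=Z\times\Gamma,\qquad\Gal(E_\infty/E_\Gamma)=\Gamma.$$
We extend $\chi$ to $G_{E_\Gamma}$ by making it trivial on the factor $\Gamma$.

We first reduce to the case $\eta_2=1$. By Lemma \ref{torsor} the equation $x\wedge y=\nu(x,y)s$ defines a continuous function $\nu:|\MM|\to F^\times$. It satisfies $\nu(aug)=\mathrm N_{E/F}(a)\nu(u)\det g$ for $a\in E^\times$ and $g\in G$. Multiplication by $\eta_2\circ\nu$ is therefore a $\Gamma$-equivariant isomorphism from $\FF_\pi$ to the sheaf attached to $\pi\otimes\eta_2^{-1}\circ\det$. So we may assume that $\pi=\Ind_B^G\chi\otimes1$.

The space $(I\otimes\chi)^Z$ consists of the functions $h$ with $h(zv)=\chi(z)^{-1}h(v)$, and $h\mapsto[g\mapsto h(g^{-1}e_1)]$ identifies it with $\pi$. The $Z$-torsor $\Sigma\to\PP^1(F)$ has a continuous section, so the $Z$-module $I\otimes\chi$ is coinduced from the trivial subgroup and has no higher cohomology. Thus the complex $C^\bullet(Z,I\otimes\chi)$ of locally constant cochains is a resolution of $\pi$ by smooth $G$-representations.

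Its term of degree $a$ is $C^\infty(Z^a,k)\otimes_kI$. Since $\Sc^b$ commutes with direct sums, it takes this term to $C^\infty(Z^a,k)\otimes_k\Sc^b(I)$, compatibly with evaluation at each point of $Z^a$. It therefore takes the whole complex to $C^\bullet(Z,\Sc^b(I)\otimes\chi)$. By Lemma \ref{shapiro} and Proposition \ref{disc}, the spectral sequence of the resolution reads
\begin{equation}\label{ss1}
H^a(Z,H^b(\Et,k)\otimes\chi)\Longrightarrow\Sc^{a+b}(\pi).
\end{equation}
The Hochschild--Serre spectral sequence of $\Et/E_\infty$ has the same initial terms:
\begin{equation}\label{ss2}
H^a(Z,H^b(\Et,k)\otimes\chi)\Longrightarrow H^{a+b}(E_\infty,\chi).
\end{equation}
Both are $\Gamma$-equivariant, for the same action on the initial terms. The rows $b\ge2$ vanish by Proposition \ref{disc}. The row $b=0$ vanishes too: an element $z$ of the abelian group $Z$ acts on $H^a(Z,\chi)$ both trivially and by the scalar $\chi(z)$, and $\chi\neq1$. Only one row is left, so we get $\Gamma$-equivariant isomorphisms
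$$\Sc^i(\pi)\cong H^{i-1}(Z,H^1(\Et,k)\otimes\chi)\cong H^i(E_\infty,\chi).$$

These groups vanish for $i=0$. They vanish for $i\ge2$, because an algebraic extension of $\Qp$ of degree divisible by $p^\infty$ has $p$-cohomological dimension at most one, \cite[Thm.\,7.1.8]{NSW}. Since $H^0(E_\infty,\chi)=0$, inflation--restriction gives
$$\Sc^1(\pi)^\Gamma\cong H^1(E_\infty,\chi)^\Gamma\cong H^1(E_\Gamma,\chi).$$
Tate's Euler characteristic formula \cite[Thm.\,7.3.1]{NSW} says that
$$\dim_kH^1(E_\Gamma,\chi)=[E_\Gamma:\Qp]+\dim_kH^0(E_\Gamma,\chi)+\dim_kH^2(E_\Gamma,\chi).$$
Here $H^0$ is zero, and $H^2$ is dual to $H^0(E_\Gamma,\chi^{-1}\omega)$ by \cite[Thm.\,7.2.6]{NSW}, so has dimension at most one. This proves \eqref{count}. The right hand side of \eqref{count} is unbounded as $\Gamma$ shrinks, so $\Sc^1(\pi)$ is infinite dimensional.
\end{proof}

\section{Main result}\label{section_main}

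From now on $F=\Qp$, the representation $\Pi$ is as in Theorem \ref{thm_A}, and $\Theta$ is an open bounded $G$-stable lattice in it. The compatibility of the $p$-adic and the mod $p$ correspondences, see \cite[\S11]{image} and \cite[Prop.\,III.55, Rem.\,III.56]{CD}, says that $\Theta/\varpi$ has length two, with constituents
$$\pi_1=\Ind_B^G\chi_1\omega\otimes\chi_2,\qquad\pi_2=\Ind_B^G\chi_2\omega\otimes\chi_1.$$
Here Galois characters are viewed as characters of $\Qp^\times$ by class field theory. The hypothesis $\chi_1\chi_2^{-1}\ne\omega^{\pm1}$ means that Theorem \ref{thm_C} applies to both. Put
$$W_m:=\Sc^1(\Theta/\varpi^m),\qquad W:=\varprojlim_mW_m.$$
The passage from $W_1$ to $W$ is the d\'evissage of \cite[\S3.3]{pas}, which we give without dualizing.

\begin{proof}[Proof of Theorem \ref{thm_A}]
By Theorem \ref{thm_C}, the functors $\Sc^0$ and $\Sc^2$ vanish on every successive extension of copies of $\pi_1$ and $\pi_2$. So $\Sc^1$ is exact on such representations. In particular, $W_1$ has a two step filtration with graded pieces $\Sc^1(\pi_1)$ and $\Sc^1(\pi_2)$, and is infinite dimensional. Moreover, the sequences
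$$0\to\Theta/\varpi^m\xrightarrow{\varpi^n}\Theta/\varpi^{m+n}\to\Theta/\varpi^n\to0$$
give exact sequences $0\to W_m\to W_{m+n}\to W_n\to0$. The transition maps of $(W_m)_m$ are thus surjective, and in the limit over $m$ we obtain exact sequences
$$0\to W\xrightarrow{\varpi^n}W\to W_n\to0.$$
Hence $W$ is torsion-free, $\varpi$-adically separated and complete, and $W/\varpi=W_1$. It follows that $\Shat^1(\Pi)=W\otimes_\OO L\neq0$.
\end{proof}

Let $K$ be an open uniform pro-$p$ subgroup of $D^\times$ and let $\mm$ be the maximal ideal of $k[[K]]$. The Schikhof dual $M:=\Hom_\OO(W,\OO)$ is a compact $\OO$-torsion-free $\OO[[K]]$-module, and $\overline M:=M/\varpi$ is the $k$-linear dual of $W_1$. The representation $\Shat^1(\Pi)$ is admissible if $M$ is finitely generated. Its $\delta$-dimension is then by definition $4-j(M\otimes_\OO L)$, where $4=\dim K$ and, for a module $V$ over a ring $\Lambda$,
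$$j(V):=\inf\{i:\Ext^i_\Lambda(V,\Lambda)\ne0\}.$$
In the present case $\Lambda=\OO[[K]]\otimes_\OO L$.

We recall the standard way of computing this number. Over a complete filtered ring whose graded ring is noetherian and Auslander regular, one has $j(V)=j(\gr V)$ for any good filtration on $V$, \cite[Ch.\,III, Thm.\,2.5.2]{LvO}. For the filtration of $M\otimes_\OO L$ by the $\varpi^nM$, $n\in\ZZ$, the graded module is $\overline M[T^{\pm1}]$ over $k[[K]][T^{\pm1}]$, so $j(M\otimes_\OO L)=j(\overline M)$. The ring $\gr_\mm k[[K]]$ is a polynomial ring in four variables of degree one, \cite[Thm.\,7.24]{DDMS}, so $4-j(\overline M)$ is the Krull dimension of $\gr_\mm\overline M$. Thus the $\delta$-dimension is the degree of the polynomial which for large $n$ gives
$$\ell(n):=\dim_k\overline M/\mm^n\overline M.$$

\begin{proof}[Proof of Theorem \ref{thm_B}]
The group $\Gamma:=K\cap E^1$ is open in $E^1$ and torsion-free, hence isomorphic to $\Zp$. Let $\gamma$ be a topological generator. By \eqref{count} for $\pi_1$ and $\pi_2$, the number
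$$c:=\dim_k\overline M/(\gamma-1)\overline M=\dim_kW_1^\Gamma$$
is finite. Since $\gamma-1\in\mm$, the topological Nakayama lemma shows that $M$ is finitely generated over $\OO[[K]]$. Moreover,
$$\ell(n)\le\dim_k\overline M/(\gamma-1)^n\overline M\le cn,$$
so the $\delta$-dimension is at most one. If $\ell(n)$ were eventually constant, Nakayama's lemma would give $\mm^n\overline M=0$ for some $n$. Then $W_1$ would be finite dimensional, which it is not. So the $\delta$-dimension is one.
\end{proof}

\begin{remar}
The argument also describes the restriction of $\Shat^1(\Pi)$ to the unramified torus. For $\Gamma=E^1\cap(1+p\OO_E)$ we have $[E^\times:\Qp^\times\Gamma^{p^n}]=(p+1)p^n$. So \eqref{count} shows that the dual of each $\Sc^1(\pi_i)$ is a finitely generated $k[[\Gamma]]$-module of rank $2(p+1)$. As $M$ is $\OO$-torsion-free, it is a finitely generated $\OO[[\Gamma]]$-module of rank $4(p+1)$.
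\end{remar}

\end{document}
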